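\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theor]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bk}{\mathbf k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sm}{\mathsf m}

\title{Sharp Low Degree Bounds for Broadcasting on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

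\begin{document}

\begin{abstract}
We study how well a polynomial of the leaves can predict the root of a
broadcast process. Huang and Mossel showed that, strictly below the
Kesten--Stigum bound and on trees of uniformly bounded growth with $N$ leaves,
polynomials of degree $c\log N$ fail. They later raised the degree to $N^c$.

We prove that on every finite tree the squared correlation attainable in degree
$D$ is at most $CD^A$ times a capacity of the tree, where $C$ and $A$ do not
depend on the tree. For diagonalizable chains with nonzero second eigenvalue
$\lambda$, it follows that degree $D$ beats degree $1$ by at most a factor
$CD^A$. This removes all growth assumptions, gives the exact rate of decay in
the depth, and covers the critical case $d\lambda^2=1$.

We also find the best exponent for the $q$-state Potts model on the $d$-ary
tree. At criticality and for $q\ge5$ it is the solution $\alpha$ of
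$\binom{2\alpha}{\alpha}=(q-2)/2$, so the degree needed to reconstruct the root
is $(\log N)^{1/\alpha+o(1)}$. For fixed $1/d<\lambda<1/\sqrt d$ the best
exponent is asymptotic to $\frac12\log_2q$ as $q\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Low degree polynomials are a standard model of restricted computation in
statistical inference; see the survey \cite{Wein}. Broadcasting on trees is an
unusual test case for this model. Belief Propagation computes the best estimate
of the root from the leaves in linear time, and yet a polynomial that does
nontrivially well may need a very large degree.

Let $d$ be the arity of the tree, $\ell$ its depth, $N$ the number of leaves and
$\lambda$ the modulus of the second eigenvalue of the chain. Counting leaves
gives information about the root when $d\lambda^2>1$ \cite{KS} and does not when
$d\lambda^2<1$ \cite{MP}. For many chains other estimators succeed below this
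\emph{Kesten--Stigum bound} \cite{Mos,Sly}. Koehler and Mossel \cite{KM} proved
that they need degree $N^{\Omega(1)}$ when $\lambda=0$, and asked about other
values of $\lambda$. Huang and Mossel treated all ergodic chains with
$d\lambda^2<1$, on trees in which \emph{every} vertex has at most $Rd^k$
descendants at distance $k$. They showed that the correlation with the root is
exponentially small in $\ell$, first for degree $c\ell/(1+\log R)$ \cite{HM24}
and then for degree $\exp(c\ell/(1+\log R))$ \cite{HM25}.

The last result is the strongest that we know of, and it leaves three questions.
The first is whether the growth condition is needed. For a Poisson
Galton--Watson tree the parameter $R$ is unbounded, so the result reaches only
degree $N^{o(1)}$. The second is what happens at $d\lambda^2=1$. The third is the
true tradeoff between degree, depth and correlation. We address all three.

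\subsection{Definitions and Main Result}

Let $T$ be a finite tree with root $\rho$ and set of leaves $L$. The leaves may
have different depths. We write $|v|$ for the depth of $v$, $\fp(v)$ for its
parent, $T_v$ for the subtree rooted at $v$, $L_k(v)$ for the set of its $k$th
descendants, and $v\wedge w$ for the nearest common ancestor. The $d$-ary tree of
depth $\ell$ is $T_{d,\ell}$.

Let $M$ be an irreducible and aperiodic transition matrix on $[q]$, $q\ge2$, with
stationary distribution $\pi$, and let $\lambda$ be the second largest modulus of
its eigenvalues. The broadcast process $(X_v)_{v\in T}$ has law
\[
 \mathbb P\{X=x\}=\pi(x_\rho)\prod_{v\ne\rho}M_{x_{\fp(v)}x_v}.
\]

\begin{defi}[Degree $D$ correlation]
A function of $x_L$ has (Efron--Stein) degree at most $D$ if it is a sum of
functions of at most $D$ leaves each. Let
\[
 \Phi_D(T)=\sup_f\frac{\var\big(\E[f(X_L)\mid X_\rho]\big)}{\var f(X_L)},
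\]
where $f$ ranges over functions of degree at most $D$ with positive variance.
\end{defi}

Thus $\Phi_D(T)$ is the largest squared correlation between such an $f$ and a
function of the root.

\begin{defi}[Capacity and admissible rates]
For $0<\theta<1$, define
\[
 \frac1{\Capa_\theta(T)}=\min_\mu\sum_{v,w\in L}\mu(v)\mu(w)\theta^{-2|v\wedge w|},
\]
where $\mu$ ranges over probability measures on $L$. We call $\theta\in(0,1)$
\emph{admissible} if $\theta>\lambda$, or if $\theta=\lambda$ and no eigenvalue
of modulus $\lambda$ has a nontrivial Jordan block.
\end{defi}

If $M$ is diagonalizable, for instance reversible, and $\lambda>0$, then
$\lambda$ itself is admissible. The same capacity governs reconstruction for the
Ising model \cite{EKPS}.

\begin{theor}\label{thm:main}
Let $\theta$ be admissible for $M$. There are constants $A$ and $C$, depending
only on $M$ and $\theta$, such that for every finite rooted tree $T$ and every
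$D\ge1$,
\[
 \Phi_D(T)\le C D^A\Capa_\theta(T).
\]
If $\lambda$ is admissible, then for every $T$ and $D$,
\begin{equation}\label{eq:clean}
 \Phi_1(T)\le\Phi_D(T)\le CD^A\,\Phi_1(T).
\end{equation}
\end{theor}

\begin{cor}\label{cor:main}
Suppose that $T$ has $N$ leaves, all at depth $\ell\ge1$.
\begin{enumerate}
\item For admissible $\theta$ we have $\Phi_D(T)\le CD^AN\theta^{2\ell}$.
\item If $\lambda$ is admissible, $d\lambda^2=1$ and $|L_k(\rho)|\le Rd^k$ for
all $k$, then $\Phi_D(T)\le CRD^A/\ell$.
\end{enumerate}
\end{cor}

For (1), keep only the terms $v=w$ in the definition of the capacity. For (2),
write the sum in that definition as
$1+(1-\theta^2)\sum_{w\ne\rho}\theta^{-2|w|}\mu(T_w)^2$. The Cauchy--Schwarz
inequality on each level gives
\begin{equation}\label{eq:NW}
 \frac1{\Capa_\theta(T)}\ge1+(1-\theta^2)\sum_{k=1}^\ell\frac{\theta^{-2k}}{|L_k(\rho)|},
\end{equation}
with equality for $T_{d,\ell}$.

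When $d\lambda^2<1$, part (1) shows, for every ergodic chain, that degree
$e^{c\ell}$ fails as soon as $N\le d^{\ell+o(\ell)}$. The shape of the tree plays
no role. Both parts apply to almost every Galton--Watson tree of finite mean $d$,
observed at generation $\ell$, because the martingale $|L_k(\rho)|/d^k$ is almost
surely bounded. By \eqref{eq:clean}, the dependence on the tree is optimal when
$\lambda$ is admissible.

We next turn to the dependence on $D$. Consider the chains
\begin{equation}\label{eq:potts}
 M=\lambda I+(1-\lambda)\mathbf 1\pi,\qquad
 \text{where $\pi$ is uniform or $q=2$.}
\end{equation}
These are the Potts chains and all ergodic two-state chains. For them we let
$\lambda$ carry its sign. Put $\beta=q-2$ in the Potts case and
$\beta=(\pi(1)\pi(2))^{-1}-4$ when $q=2$. Let $\alpha=0$ if $\beta\le2$, and
otherwise let $\alpha>0$ solve
\[
 \binom{2\alpha}{\alpha}:=\frac{\Gamma(2\alpha+1)}{\Gamma(\alpha+1)^2}=\frac\beta2 .
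\]
Finally, set
\[
 c_\ell=\Capa_{|\lambda|}(T_{d,\ell})
 =\Big(1+(1-\lambda^2)\sum_{k=1}^\ell(d\lambda^2)^{-k}\Big)^{-1}.
\]

\begin{theor}\label{thm:critical}
Fix $d\ge2$, $\eta>0$ and $\pi$ as in \eqref{eq:potts}. There are
$\varepsilon>0$ and $C$ such that every chain \eqref{eq:potts} with
$|d\lambda^2-1|\le\varepsilon$ satisfies, for all $\ell\ge0$ and $D\ge1$,
\[
 C^{-1}\min\{1,D^{\alpha-\eta}c_\ell\}\le\Phi_D(T_{d,\ell})\le CD^{\alpha+\eta}c_\ell .
\]
\end{theor}

At $d\lambda^2=1$ we have $c_\ell\asymp1/\ell$. For the Potts model with
$q\ge5$, polynomials of degree $\ell^s$ therefore have vanishing correlation with
the root if $s<1/\alpha$, and achieve correlation bounded away from zero if
$s>1/\alpha$. For example, $\alpha=1$ for $q=6$ and $\alpha=2$ for $q=14$. In
particular, the $N^c$ bound of \cite{HM25} is false at criticality, and for
$q\ge7$ so is the $c\log N$ bound of \cite{HM24}. As $d\lambda^2\uparrow1$, the
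threshold degree is $(d\lambda^2)^{-(1+o(1))\ell/\alpha}$.

By Stirling's formula, $\alpha\sim\frac12\log_2q$ as $q\to\infty$. For large $q$
this exponent persists far from the threshold.

\begin{theor}\label{thm:largeq}
Fix $d\ge2$, $1/d<\lambda<1/\sqrt d$ and $\eta>0$. For every sufficiently large
$q$ there is $C$ such that the $q$-state Potts chain satisfies, for all
$\ell\ge0$ and $D\ge1$,
\[
 C^{-1}\min\big\{1,D^{(\frac12-\eta)\log_2q}(d\lambda^2)^\ell\big\}
 \le\Phi_D(T_{d,\ell})\le CD^{(\frac12+\eta)\log_2q}(d\lambda^2)^\ell .
\]
\end{theor}

This is the whole ferromagnetic range in which reconstruction below the
Kesten--Stigum bound is possible for large $q$ \cite{Mos}. Our last statement
describes what survives when $\lambda$ is not admissible.

\begin{prop}\label{prop:jordan}
For every ergodic $M$ with $d\lambda^2\le1$ and every fixed $D$, we have
$\Phi_D(T_{d,\ell})\to0$ as $\ell\to\infty$. However, for large $d$ there is a
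three-state chain with $d\lambda^2=1$ for which
$\Phi_2(T_{d,\ell})/\Phi_1(T_{d,\ell})\to\infty$.
\end{prop}

So the hypothesis in \eqref{eq:clean} cannot be dropped. We do not determine the
best exponent $A$ for general chains, nor for a fixed Potts chain far from the
threshold.

\subsection{Signal-to-Noise Ratios and Proof Overview}

We follow one number for each vertex and each degree. The \emph{signal} of $f$ is
the size of the function $x\mapsto\E[f\mid X_u=x]$, modulo constants. Its
\emph{noise} is $\var(f\mid X_u=z)$ for a single state $z$. Let $\gamma_D(u)$ be
the largest ratio of squared signal to noise in degree $D$.

{\bf Sketch of the proof.} Suppose that $T$ is $d$-ary and that $M$ has positive
entries, and index $\gamma_D$ by the height $n$.

{\bf I. Edges.} An edge multiplies the signal by at most $\theta$ and adds noise
proportional to the squared signal. It turns $\gamma$ into at most
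$\theta^2\gamma/(1+\kappa\gamma)$, for a constant $\kappa>0$.

{\bf II. Branching.} Given $X_u=z$ the branches are independent, so the
orthogonal decomposition by degree is a tensor product. In a term of degree at
most $D$, only one branch can have degree above $D/2$. Together with I this gives
\[
 \gamma_D(n+1)\le\frac{d\theta^2\gamma_D(n)}{1+\kappa\gamma_D(n)}
 \big(1+C\gamma_{\lfloor D/2\rfloor}(n)\big).
\]

{\bf III. Comparison.} If the bound we propose for degree $D$ is a large multiple
of the bound for degree $D/2$, then the denominator absorbs the last factor. No
slack in $d\theta^2$ is used, which is why the argument works at criticality and
on irregular trees.

Zero entries of $M$ invalidate I, and we get around this by working with several
levels at once. For Theorem~\ref{thm:critical} we compute the two competing
quadratic terms precisely.

Several ingredients come from earlier work. Induction by doubling the degree, and
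the use of tensor products in it, are from \cite{HM25}. The quantity $\gamma_D$
is a degree-restricted relative of the discrepancy that Janson and Mossel
\cite{JM} introduced for robust reconstruction; the adapted norm and the scheme
of contracting and then tensorizing are theirs. The role of the sign of $\beta-2$
for unrestricted estimators is due to Sly \cite{Sly} in the Potts case; see
\cite{LN} for two states.

\begin{itemize}
\item Section~\ref{sec:tools} defines $\gamma_D$ and proves a tensorization lemma.
\item Section~\ref{sec:overall} deduces Theorem~\ref{thm:main} from one inductive
step.
\item Section~\ref{sec:deg1} treats degree $1$ polynomials, and
Sections~\ref{sec:step1} and~\ref{sec:step2} prove the inductive step.
\item Sections~\ref{sec:critical} and~\ref{sec:largeq} prove
Theorems~\ref{thm:critical} and~\ref{thm:largeq}.
\item Appendix~\ref{sec:jordan} proves Proposition~\ref{prop:jordan}.
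\end{itemize}

\section{Additional Notations and Tools}\label{sec:tools}

Let $U$ be the space of functions on $[q]$ modulo constants. The matrix $M$ acts
on $U$ with spectral radius $\lambda$. Since $\theta$ is admissible, a rescaled
real Jordan basis gives a Euclidean norm on $U$ with
\[
 \|Mh\|\le\theta\|h\|.
\]
Tensor powers of $U$ carry the induced Euclidean norm. Fix $C_0\ge1$ with
$|h(x)-h(y)|\le C_0\|h\|$ for all $h,x,y$. Constants may depend on $M$ and
$\theta$ unless we say otherwise. They never depend on the tree or on the degree.

Let $V_D(u)$ be the space of functions of degree at most $D$ of the leaves of
$T_u$. When $u$ is clear, $\E^z$, $\var^z$ and $\cov^z$ refer to conditioning on
$X_u=z$. We write $\E_uf$ for the function $z\mapsto\E^zf$.

\begin{defi}
Let $\gamma_D(u)$ be the least $\gamma\ge0$ such that
\[
 \|\E_uf\|^2\le\gamma\var^zf\qquad\text{for all }f\in V_D(u),\ z\in[q],
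\]
and let $\gamma_D(u)=\infty$ if there is none. For a constant $\kappa>0$ to be
chosen, put
\[
 \hg_D(u)=\frac{\gamma_D(u)}{1+\kappa\gamma_D(u)}\in[0,1/\kappa].
\]
For $T_{d,n}$ we abbreviate the values at the root by $\gamma_D(n)$, $\hg_D(n)$
and $\Phi_D(n)$.
\end{defi}

Note that $\gamma_0=0$ and that $\gamma_D$ is nondecreasing in $D$. Since
$\var f\ge\min_z\var^zf$ and $\Phi_D\le1$,
\begin{equation}\label{eq:Phigamma}
 \Phi_D(T)\le C\hg_D(\rho).
\end{equation}

\subsection{Tensorization}
Let $(T_v)_{v\in W}$ be a finite family of rooted trees. For $\by\in[q]^W$, let
$\E^\by$ refer to independent broadcast processes on them, with root values
$y_v$. Let $f$ be a function of their leaves and put $F(\by)=\E^\by f$.

For $S\subseteq W$, let $\nabla_SF(\by)\in U^{\otimes S}$ be the class of the
function $\bx_S\mapsto F(\bx_S,\by_{W\setminus S})$. Thus
$\nabla_\emptyset F=F$, and we write $\nabla_v$ for $\nabla_{\{v\}}$. Expanding
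$\bigotimes_v(\delta_{y_v}+(\delta_{x_v}-\delta_{y_v}))$ gives
\begin{equation}\label{eq:taylor}
 F(\bx)=\sum_{S\subseteq W}\partial_SF(\bx;\by),\qquad
 \partial_SF(\bx;\by):=\Big(\bigotimes_{v\in S}(\delta_{x_v}-\delta_{y_v})\Big)\nabla_SF(\by),
\end{equation}
and $|\partial_SF(\bx;\by)|\le C_0^{|S|}\|\nabla_SF(\by)\|$.

Let $f=\sum_Sf_S$ be the Efron--Stein decomposition under $\E^\by$, with each tree
regarded as one coordinate. Let $e_S(\by)$ be the $L^2$ norm of $f_S$. Then
$\sum_Se_S(\by)^2=\E^\by f^2$.

\begin{lemma}\label{lem:tensor}
Let $\mathcal K\subset\mathbb Z_{\ge0}^W$ be finite and closed under decreasing
coordinates, and let $f\in\sum_{\bk\in\mathcal K}\bigotimes_vV_{k_v}(v)$. For each
$v$, let $g_v$ be a finite nondecreasing function on the values of $k_v$ that
occur in $\mathcal K$, with $g_v(0)=0$ and $\gamma_k(v)\le g_v(k)$. Then
\[
 \|\nabla_SF(\by)\|^2\le s_S\,e_S(\by)^2,\qquad
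 s_S:=\sum_{\bk\in\mathcal K:\ \operatorname{supp}\bk=S}\ \prod_{v\in S}\Delta g_v(k_v),
\]
where $\Delta g(k)=g(k)-g(k-1)$.
\end{lemma}

\begin{proof}
If $\gamma_k(v)<\infty$ and $h\in V_k(v)$ vanishes almost surely given $X_v=y_v$,
then $\E_vh$ is constant, hence zero. We may therefore work modulo such
functions. Let $\mathcal H_k(v)=V_k(v)\ominus V_{k-1}(v)$, with respect to the law
given $X_v=y_v$. Let $J_{v,k}:\mathcal H_k(v)\to U$ be the restriction of $\E_v$.
By the definition of $\gamma_k(v)$,
\begin{equation}\label{eq:partial}
 \sum_{j=1}^kJ_{v,j}J_{v,j}^*\preceq g_v(k)I .
\end{equation}

The component $f_S$ lies in the orthogonal sum of the spaces
$\bigotimes_{v\in S}\mathcal H_{k_v}(v)$, over $\bk\in\mathcal K$ with support
$S$. No other component $f_{S'}$ contributes to $\nabla_SF(\by)$. Indeed, it has
mean zero in each coordinate of $S'\setminus S$ and is constant in each
coordinate of $S\setminus S'$. Hence $\nabla_SF(\by)=Jf_S$ for an operator $J$
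with
\[
 JJ^*=\sum_{\bk\in\mathcal K:\ \operatorname{supp}\bk=S}\ \bigotimes_{v\in S}J_{v,k_v}J_{v,k_v}^* .
\]
Fix $v\in S$. When the other indices are fixed, $k_v$ runs over an initial
interval of positive integers. By \eqref{eq:partial}, replacing every
$J_{v,k}J_{v,k}^*$ by $\Delta g_v(k)I$ can only increase the sum in the
semidefinite order. Doing so for each $v$ in turn gives $JJ^*\preceq s_SI$.
\end{proof}

Our main application has $W=L_m(u)$, where $T_u$ has no leaf of depth less than
$m$, and $\mathcal K=\{\bk:\sum_vk_v\le D\}$. Fix $z$, and $f\in V_D(u)$ with
$\E^zf=0$. By the Markov property, $\E_uf=\E_uF(X_W)$ and
\begin{equation}\label{eq:energy}
 \var^zf=e_0^2+\sum_{v\in W}e_v^2+e_*^2,
\end{equation}
where
\[
 e_0^2=\E^zF(X_W)^2,\qquad e_v^2=\E^ze_{\{v\}}(X_W)^2,\qquad
 e_*^2=\E^z\sum_{|S|\ge2}e_S(X_W)^2 .
\]
We fix $\by^*$ with $\sum_{|S|\ge2}e_S(\by^*)^2\le e_*^2$.

\subsection{Capacity}

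\begin{lemma}\label{lem:cap}
Write $c_u=\Capa_\theta(T_u)$.
\begin{enumerate}
\item If $c_u<\theta^{2n}$, then $T_u$ has no leaf of depth at most $n$, and
\[
 \theta^{2n}\sum_{v\in L_n(u)}c_v\le\frac{c_u}{1-\theta^{-2n}c_u}.
\]
\item If $\lambda>0$, then $\Phi_1(T)\ge\Capa_\lambda(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point mass at a leaf of depth $k$ shows that $c_u\ge\theta^{2k}$. Next, mix the
optimal measures of the trees $T_v$, $v\in L_n(u)$, with weights proportional to
$c_v$. This gives $1/c_u\le\theta^{-2n}(1+1/\sum_vc_v)$, and (1) follows.

Part (2) is the usual second moment estimate. Take a complex eigenfunction $\phi$
whose eigenvalue $\omega$ has modulus $\lambda$, normalized by $\pi(|\phi|^2)=1$.
The function $f=\sum_{v\in L}\mu(v)\omega^{-|v|}\phi(X_v)$ has mean zero and
satisfies
\[
 \E[f\mid X_\rho]=\phi(X_\rho),\qquad
 \E|f|^2=\sum_{v,w}\mu(v)\mu(w)\lambda^{-2|v\wedge w|}.
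\]
For the optimal $\mu$, its real or imaginary part has the required correlation.
\end{proof}

\section{The overall inductive argument}\label{sec:overall}

From now on $D'=\lfloor D/2\rfloor$. The inductive step is the following.

\begin{prop}\label{prop:step}
There are $m\ge1$ and $\kappa\in(0,\frac12]$ such that for every $B$ there is
$C_B$ with the following property. Suppose that $T_u$ has no leaf of depth less
than $2m$, and put $\hL_{k,n}=\sum_{v\in L_n(u)}\hg_k(v)$. If $\hL_{D,n}\le B$ and
$\hL_{D',n}\le\frac12$ for $n\in\{m,2m\}$, then
\[
 \gamma_D(u)\le\theta^{2m}\hL_{D,m}\big(1+C_B\hL_{D',m}\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that for a large constant $K$,
\begin{equation}\label{eq:claim}
 \hg_{2^j-1}(u)\le K^jc_u\qquad\text{for all }j\ge0\text{ and }u\in T.
\end{equation}
This is trivial for $j=0$. To pass from $j-1$ to $j$, we use induction on the
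height of $u$. Put $D=2^j-1$, so that $D'=2^{j-1}-1$, and let $t=K^jc_u$. We may
assume that $t<1/\kappa$.

Then $c_u\le t/K\le\theta^{4m}/2$ if $K$ is large. By Lemma~\ref{lem:cap}, $T_u$
has no leaf of depth at most $2m$, and for $n\in\{m,2m\}$,
\[
 \theta^{2n}\sum_{v\in L_n(u)}c_v\le c_u(1+2\theta^{-4m}c_u)\le2c_u .
\]
The two induction hypotheses give
\[
 \hL_{D,n}\le B:=2\theta^{-4m}/\kappa,\qquad
 \hL_{D',n}\le2\theta^{-4m}t/K,\qquad
 \theta^{2m}\hL_{D,m}\le t(1+2\theta^{-4m}t/K).
\]
Here $B$ does not depend on $K$. For large $K$, Proposition~\ref{prop:step}
applies and yields
\[
 \gamma_D(u)\le t(1+Ct/K)\le t(1+\kappa t)\le\frac t{1-\kappa t}.
\]
This says that $\hg_D(u)\le t$, and proves \eqref{eq:claim}.

For general $D\ge1$, take $j=\lceil\log_2(D+1)\rceil\le1+\log_2D$. By
\eqref{eq:Phigamma}, the first assertion holds with $A=\log_2K$. The second
follows from Lemma~\ref{lem:cap}(2).
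\end{proof}

\section{Variance Estimates for degree 1 polynomials}\label{sec:deg1}

Fix $r$ such that $M^r$ has positive entries. Define a seminorm on $U$ by
\[
 b(h)^2=\sum_x\pi(x)\var_{M(x,\cdot)}(h)=\var_\pi(h)-\var_\pi(Mh).
\]
Its kernel can be nontrivial when $M$ has zero entries. This degeneracy was
analyzed in \cite[Appendix A]{HM24}. We need estimates for it that are uniform
over all trees.

\begin{lemma}\label{lem:observe}
There is $C_1\ge1$ such that, whenever $s_j,t_j\in U$ satisfy
$s_{j-1}=M(s_j+t_j)$ for $1\le j\le r$,
\[
 \|s_0\|\le C_1\sum_{j=1}^r\big(\theta^j\|t_j\|+b(s_j)\big).
\]
\end{lemma}

\begin{proof}
Both sides are seminorms of $(s_r,t_1,\dots,t_r)$, so it suffices to show that
the sum is a norm. If it vanishes, then all $t_j=0$ and
$\var_\pi(M^rs_r)=\var_\pi(s_r)$. Since $M^r$ is positive, $s_r=0$ in $U$.
\end{proof}

In the rest of this section $W=L_m(u)$, and depths are measured from $u$. Let
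$G(\bx)=\sum_{v\in W}h_v(x_v)$ be a degree $1$ function. For $|w|\le m$ put
$h_w=M^{m-|w|}\sum_{v\in W\cap T_w}h_v$, so that $h_u=\E_uG$. As in
\cite[Section 4]{HM24}, we have a decomposition into martingale differences,
\begin{equation}\label{eq:mart}
 G(X_W)=h_u(X_u)+\sum_{1\le|w|\le m}\big(h_w(X_w)-Mh_w(X_{\fp(w)})\big).
\end{equation}
If $|w|>r$, then $X_{\fp(w)}$ takes each value with probability at least
$c=\min_{x,y}M^r_{xy}$, whatever the value of $X_u$. Hence
\begin{equation}\label{eq:varlower}
 \var^zG\ge c\sum_{r<|w|\le m}b(h_w)^2\qquad\text{for every }z.
\end{equation}

\begin{lemma}\label{lem:sup}
Let $m\ge2r$. For each $n$ there is $C=C(M,m,n)$ such that, if $G$ has degree $1$
and involves at most $n$ vertices of $W$, then $G(\bx)^2\le C\,\E^zG(X_W)^2$ for
every $z$ and every $\bx$ with $\mathbb P\{X_W=\bx\}>0$.
\end{lemma}

\begin{proof}
The paths from $u$ to these vertices form one of finitely many trees. By finite
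dimensionality, it suffices to show that $\E^zG^2=0$ implies $G(X_W)=0$ almost
surely under the stationary law.

By \eqref{eq:varlower}, $b(h_w)=0$ for $|w|>r$. The term of \eqref{eq:mart}
indexed by $w$ has stationary second moment $b(h_w)^2$. Therefore
$G(X_W)=\sum_{|w|=r}h_w(X_w)$ almost surely. For $|w|=r$, apply
Lemma~\ref{lem:observe} with $s_j=\sum_{w'\in L_j(w)}h_{w'}$ and $t_j=0$. It shows
that $h_w$ is constant. So $G(X_W)$ is almost surely constant, and the constant is
zero because $\pi(z)>0$.
\end{proof}

The trivial bound on the signal is $\|h_u\|\le\theta^m\sum_v\|h_v\|$. The next
lemma lets us charge any fraction of each term to the variance. It is essential
that the remaining terms keep the coefficient $\theta^m$.

\begin{lemma}\label{lem:control}
For all large $m$ there is $C_2=C_2(M,\theta,m)$ such that, for every degree $1$
function $G$, every $z$ and all $\eta_v\in[0,1]$,
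\[
 \|h_u\|\le\theta^m\sum_{v\in W}(1-\eta_v)\|h_v\|
 +C_2\Big(\sum_{v\in W}\eta_v^2\Big)^{1/2}(\var^zG)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $U$ onto $\ker b$. The contraction
$\theta^{-1}M\Pi$ has spectral radius less than $1$. Otherwise it has a complex
eigenvector $s$ with $\|\Pi s\|=\|s\|$. Then $s$ lies in the complexification of
$\ker b$, where $M$ preserves $\var_\pi$. But $s$ is then also an eigenvector of
$M$ with eigenvalue of modulus $\theta<1$, a contradiction. So for large $m$ we
have
\begin{equation}\label{eq:MPi}
 \|(M\Pi)^{m-2r}\|\le\theta^{m-2r}/C_1 .
\end{equation}

Let $H\subseteq W$ be nonempty, and let $\bar H$ be the union of the paths from
$u$ to $H$. Put
\[
 s_j=\sum_{|w|=j,\ w\in\bar H}h_w,\qquad
 t_j=\sum_{|w|=j,\ w\notin\bar H,\ \fp(w)\in\bar H}h_w,\qquad
 b_H=\sum_{w\in\bar H,\ |w|>r}b(h_w).
\]
Then $s_0=h_u$ and $s_{j-1}=M(s_j+t_j)$. Moreover,
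\[
 \sum_{j=1}^m\theta^j\|t_j\|\le\theta^m\sum_{v\notin H}\|h_v\|,\qquad
 \sum_{j>r}b(s_j)\le b_H .
\]
For $r<j\le m-r$, write the recursion as
$s_{j-1}=M\Pi s_j+Mt_j+M(s_j-\Pi s_j)$, and note that
$\|s_j-\Pi s_j\|\le Cb(s_j)$. Iterating and using \eqref{eq:MPi}, we get
\[
 \|s_0\|\le\sum_{j=1}^{m-r}\theta^j\|t_j\|+\frac{\theta^{m-r}}{C_1}\|s_{m-r}\|+Cb_H .
\]
Now bound $\|s_{m-r}\|$ by Lemma~\ref{lem:observe}. The result is
\[
 \|h_u\|\le\theta^m\sum_{v\notin H}\|h_v\|+Cb_H ,
\]
and this also holds for $H=\emptyset$, with $b_H=0$.

Take $H=\{v:\eta_v>t\}$ and integrate over $t\in[0,1]$. The last term becomes
$C\sum_{|w|>r}\eta_wb(h_w)$, where $\eta_w=\max_{v\in W\cap T_w}\eta_v$. Since
$\sum_{|w|>r}\eta_w^2\le m\sum_{v\in W}\eta_v^2$, the lemma follows from the
Cauchy--Schwarz inequality and \eqref{eq:varlower}.
\end{proof}

We now fix $m\ge2r$ as in Lemma~\ref{lem:control}, and a positive
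$\kappa\le\min\{\frac12,\theta^{2m}/C_2^2\}$.

\section{Induction Step 1: An a priori bound}\label{sec:step1}

In this section and the next, $T_u$ has no leaf of depth less than $m$. We write
$W=L_m(u)$ and $\Lambda_k=\sum_{v\in W}\gamma_k(v)$. We first show that control
of degree $D'$ makes $\gamma_D$ bounded $m$ levels higher, even if some of the
values $\gamma_D(v)$ are infinite.

\begin{lemma}\label{lem:apriori}
If $\Lambda_{D'}\le1$ and $\sum_{v\in W}\min\{1,\gamma_D(v)\}\le B$, then
$\gamma_D(u)\le C(B)$.
\end{lemma}

\begin{proof}
Let $H=\{v\in W:\gamma_D(v)>1\}$, so that $|H|\le B$. For $v\in H$ and $y\in[q]$,
choose a linear map $P_v^y:V_D(v)\to V_{D'}(v)$ with two properties. It is the
identity on $V_{D'}(v)$, and $h-P_v^yh$ is orthogonal to $V_{D'}(v)$ given
$X_v=y$. Such a map is obtained by choosing an orthogonal projection for each
element of a basis of a complement of $V_{D'}(v)$.

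Fix $z$, and $f\in V_D(u)$ with $\E^zf=0$. Let $P^\by$ act as $P_v^{y_v}$ on the
variables of $T_v$ for $v\in H$, and as the identity elsewhere. Define
\[
 G_\bx(\by)=\E^\bx[P^\by f],\qquad \bx,\by\in[q]^W .
\]
This function has three properties.
\begin{enumerate}
\item $G_\bx(\bx)=\E^\bx f$, because $P_v^y$ preserves the mean given $X_v=y$.
\item $G_\bx$ has degree $1$ in the variables $\by_H$. Indeed, $f$ is a sum of
products $\prod_vf_v$ of total degree at most $D$. In each product all factors
but at most one have degree at most $D'$, and those factors are fixed by every
$P_v^y$.
\item $G_\bx(\by)^2\le e^{C_0^2(1+B)}\E^\by f^2$.
\end{enumerate}
To see (3), apply Lemma~\ref{lem:tensor} to $P^\by f$, with $g_v(k)=\gamma_k(v)$
and with $\mathcal K$ the box whose sides are $D'$ on $H$ and $D$ off $H$. By
\eqref{eq:taylor} and the Cauchy--Schwarz inequality,
\[
 G_\bx(\by)^2\le\prod_{v\in H}\big(1+C_0^2\gamma_{D'}(v)\big)
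 \prod_{v\notin H}\big(1+C_0^2\gamma_D(v)\big)\ \E^\by(P^\by f)^2 ,
\]
and $P^\by$ does not increase the second moment under $\E^\by$.

For every $\bx$ of positive probability, Lemma~\ref{lem:sup} now gives
\[
 (\E^\bx f)^2=G_\bx(\bx)^2\le C(B)\,\E^zG_\bx(X_W)^2\le C'(B)\var^zf .
\]
Each value of $\E_uf$ is an average of $\E^\bx f$ over such $\bx$.
\end{proof}

\section{Induction Step 2: Linearization and the proof of
Proposition~\ref{prop:step}}\label{sec:step2}

The next lemma says that $F$ is close to a degree $1$ function. It is valid for
any value of $m$.

\begin{lemma}\label{lem:linear}
Suppose that $\Lambda_{D'}\le1$ and $\Lambda_D<\infty$. In the setting of
\eqref{eq:energy}, there is a degree $1$ function $G$ such that for all $\bx$,
\[
 |(F-G)(\bx)|+\sum_{v\in W}\|\nabla_v(F-G)(\bx)\|
 \le\omega:=C\sqrt{\Lambda_D\Lambda_{D'}}\ e_* .
\]
\end{lemma}

\begin{proof}
Let $G$ consist of the terms with $|S|\le1$ in \eqref{eq:taylor}, taken at
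$\by=\by^*$. The left side is at most
$\sum_{|S|\ge2}(2C_0)^{|S|}\|\nabla_SF(\by^*)\|$. Apply Lemma~\ref{lem:tensor} with
$g_v(k)=\gamma_k(v)$. At most one $k_v$ exceeds $D'$, so
\[
 s_S\le\sum_{v\in S}\gamma_D(v)\prod_{w\in S\setminus\{v\}}\gamma_{D'}(w).
\]
Consequently
\[
 \sum_{|S|\ge2}(2C_0)^{2|S|}s_S\le4C_0^2\Lambda_D\big(e^{4C_0^2\Lambda_{D'}}-1\big)
 \le C\Lambda_D\Lambda_{D'} .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:fine}
If $\Lambda_{D'}\le1$ and $\Lambda_D<\infty$, then
\[
 \gamma_D(u)\le\theta^{2m}\sum_{v\in W}\hg_D(v)+C(1+\Lambda_D)\Lambda_D\Lambda_{D'} .
\]
\end{lemma}

\begin{proof}
Take $G=\sum_vh_v$ from Lemma~\ref{lem:linear}, and put $\eta_v=\kappa\hg_D(v)$.
We have $\|\E_uf\|\le\|h_u\|+C\omega$ and $(\var^zG)^{1/2}\le e_0+\omega$. Since
$h_v=\nabla_vG$, Lemma~\ref{lem:tensor} also gives
\[
 \|h_v\|\le\sqrt{\gamma_D(v)}\,e_v+\E^z\|\nabla_v(F-G)(X_W)\| .
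\]
Insert these bounds in Lemma~\ref{lem:control}. As $\sum_v\eta_v^2\le\Lambda_D$,
\[
 \|\E_uf\|\le\theta^m\sum_v(1-\eta_v)\sqrt{\gamma_D(v)}\,e_v
 +C_2\Big(\sum_v\eta_v^2\Big)^{1/2}e_0
 +C\sqrt{(1+\Lambda_D)\Lambda_D\Lambda_{D'}}\ e_* .
\]
Now apply the Cauchy--Schwarz inequality with \eqref{eq:energy}. The lemma
follows from $C_2^2\le\theta^{2m}/\kappa$ and the identity
$(1-\eta_v)^2\gamma_D(v)+\eta_v^2/\kappa=\hg_D(v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Since $\kappa\le\frac12$, we always have $\min\{1,\gamma\}\le2\hg$, and we have
$\gamma\le2\hg$ when $\hg\le\frac12$. By the hypotheses for $n=2m$,
Lemma~\ref{lem:apriori} applies at each $v\in L_m(u)$. It gives
$\gamma_D(v)\le C(2B)$, and therefore $\Lambda_D\le(1+\kappa C(2B))\hL_{D,m}$.
Also $\Lambda_{D'}\le2\hL_{D',m}\le1$. The proposition now follows from
Lemma~\ref{lem:fine} and $\hL_{D,m}\le B$.
\end{proof}

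\section{Optimal Exponent: Near the Threshold}\label{sec:critical}

Let $M$ be as in \eqref{eq:potts}, let the tree be $d$-ary, and put
$\sigma=d\lambda^2$. We identify $U$ with the mean zero functions in $L^2(\pi)$
and use that norm. Then $M$ acts on $U$ as multiplication by $\lambda$, and we
take $\theta=|\lambda|$.

The preceding results are uniform for $\sigma\in[\frac12,\frac32]$. In this range
$\lambda^2\le\frac34$, so we can fix $r$ with $M^j_{xy}\ge\pi(y)/2$ for all
$j\ge r$. For $m>r$, the last level of \eqref{eq:mart} gives
$\var^zG\ge\frac18\sum_{v\in W}\|h_v\|^2$, which implies Lemmas~\ref{lem:sup}
and~\ref{lem:control} directly. Hence Proposition~\ref{prop:step} and
\eqref{eq:claim} hold for every $m>r$, with $\kappa$ and all constants depending
only on $\pi$, $d$ and $m$.

Let $\sm:U\otimes U\to U$ be given by $\sm(g\otimes h)=gh-\pi(gh)$. Multiplication
by $\phi\in U$ on $L^2(\pi)$ has squared Hilbert--Schmidt norm $\sum_x\phi(x)^2$.
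Removing the row and the column of the constant function, we get
\begin{equation}\label{eq:beta}
 \|\sm^*\phi\|^2=\sum_x\phi(x)^2-2\|\phi\|^2=\beta\|\phi\|^2 .
\end{equation}

\subsection{A second order recursion}
Put $\tau=(d-1)/(2d)$.

\begin{prop}\label{prop:second}
There is $C_*=C_*(\pi,d)$ such that for every $m$ there are $x_0,\varepsilon>0$
with the following property. Let $|\sigma-1|\le\varepsilon$ and
$0=g(0)\le\dots\le g(D)=x\le x_0$. Put
\[
 s=\sum_{i,k\ge1,\ i+k\le D}\Delta g(i)\Delta g(k),\qquad
 \Theta=\sigma^mx+\tau m(\beta s-2x^2).
\]
\begin{enumerate}
\item If $\gamma_k(n)\le g(k)$ for $1\le k\le D$, then
$\gamma_D(n+m)\le\Theta+C_*\sqrt m\,x^2$.
\item If $\Phi_k(n)\ge g(k)$ for $1\le k\le D$, then
$\Phi_D(n+m)\ge\Theta-C_*x^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Constants in $O(\cdot)$ depend only on $\pi$ and $d$, while those in $O_m(\cdot)$
may also depend on $m$. Note that $s\le x^2$. Choose $\varepsilon$ so that
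$|\sigma^i-1|\le1/(2m)$ for $i\le2m$.

Let $u$ have height $n+m$, and let $W=L_m(u)$. For a pair $\{v,w\}\subseteq W$,
let $j=j(v,w)$ be the distance from $v$ to $v\wedge w$. Each $j\in[m]$ occurs for
$\tau d^{m+j}$ pairs. Therefore
\begin{equation}\label{eq:pairs}
 \sum_{\{v,w\}}\lambda^{2m+2j}=\tau m+O(1),\qquad
 \sum_{\{v,w\}}\big(|\lambda|^{2m+3j}+|\lambda|^{3m+j}+\lambda^{4m}\big)=O(1).
\end{equation}
Fix a unit vector $\phi\in U$. For $Q\in U\otimes U$,
\begin{equation}\label{eq:pairsignal}
 \E[\phi(X_u)Q(X_v,X_w)]=\lambda^{m+j}\langle\sm^*\phi,Q\rangle .
\end{equation}

{\bf Part 1: The upper bound.} Take $z$, $f$ and $F$ as in \eqref{eq:energy}, and
let $Z=\lambda^m\sum_{v\in W}\phi(X_v)$. We have $\E^zZ=O(1)$ and
$\E^z[\phi(X_v)\phi(X_w)]=\lambda^{2j}(1+O(|\lambda|^{m-j}))$. So
\eqref{eq:pairs} gives
\[
 \var^zZ=2\tau m+O(1).
\]
Define $\phi'\in U$ by $\cov^z(Z,h(X_v))=\lambda^m\langle\phi',h\rangle$ for
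$h\in U$. By symmetry it does not depend on $v$. It satisfies $\|\phi'\|=O_m(1)$
and $\sigma^m\langle\phi',\phi\rangle=\var^zZ$. Consider the linear functional
\[
 \mathcal R(F)=\E[\phi(X_u)F(X_W)]-x\cov^z(Z,F(X_W))
 -\lambda^m\sum_{v\in W}\E^z\langle\phi-x\phi',\nabla_vF(X_W)\rangle .
\]
It has norm $O_m(1)$, and it vanishes on all degree $1$ functions by the choice
of $\phi'$.

Expand $F$ by \eqref{eq:taylor} at $\by^*$, and use Lemma~\ref{lem:tensor} with
$g_v=g$. For $|S|\ge3$ we have $s_S\le x^3$. For $S=\{v,w\}$ we have $s_S=s$, and
$\partial_SF(\cdot\,;\by^*)$ differs from $Q=\nabla_SF(\by^*)\in U\otimes U$ by a
degree $1$ function. Since $\E^zh(X_w)=\lambda^mh(z)$ for $h\in U$, equations
\eqref{eq:beta} and \eqref{eq:pairsignal} give
\[
 |\mathcal R(Q)|\le\big(\sqrt\beta\,|\lambda|^{m+j}+O(\lambda^{2m})+O_m(x)\big)\|Q\| .
\]
By \eqref{eq:pairs}, these coefficients have $\ell^2$ norm at most
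$\sqrt{\beta\tau m}+O(1)$ over all pairs, provided $x_0$ is small. Hence
\[
 \mathcal R(F)^2\le\big(\beta\tau ms+O(\sqrt m\,x^2)\big)e_*^2 .
\]
The definition of $\mathcal R$ and Lemma~\ref{lem:tensor} also give
\[
 |\langle\phi,\E_uf\rangle|\le x(\var^zZ)^{1/2}e_0
 +|\lambda|^m\|\phi-x\phi'\|\sqrt x\sum_ve_v+|\mathcal R(F)| .
\]
Apply the Cauchy--Schwarz inequality with \eqref{eq:energy}, and observe that
\[
 x^2\var^zZ+\sigma^mx\|\phi-x\phi'\|^2=\sigma^mx-x^2\var^zZ+O_m(x^3).
\]
Since $\phi$ and $z$ were arbitrary, this proves (1).

{\bf Part 2: The lower bound.} For $v\in W$ and $h\in U$, let $\zeta_i^v(h)$ be
the orthogonal projection of $h(X_v)$ onto $V_i(v)\ominus V_{i-1}(v)$ under the
stationary law. The quadratic form $\E\zeta_i^v(h)^2$ is a multiple of $\|h\|^2$.
This is clear for $q=2$, and it follows from permutation symmetry in the Potts
case. The multiple is the length of the interval $I_i=(\Phi_{i-1}(n),\Phi_i(n)]$,
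where $\Phi_0=0$. Consequently $\E_v\zeta_i^v(h)=|I_i|h$.

Let $I'_k=(g(k-1),g(k)]$, and define
\[
 \xi_k^v(h)=\sum_{i:\ |I_i|>0}\frac{|I_i\cap I'_k|}{|I_i|}\,\zeta_i^v(h).
\]
Since $g(k)\le\Phi_k(n)$, this polynomial has degree at most $k$. By construction
and by Jensen's inequality,
\begin{equation}\label{eq:xi}
 \E_v\xi_k^v(h)=\Delta g(k)h,\qquad
 \E\Big(\sum_k\xi_k^v(h_k)\Big)^2\le\sum_k\Delta g(k)\|h_k\|^2 .
\end{equation}
Put $\xi^v=\sum_{k\le D}\xi_k^v(\phi)$ and
$Q_{vw}=\sum_{i+k\le D}(\xi_i^v\otimes\xi_k^w)(\sm^*\phi)$. Our estimator is
\[
 f=\lambda^m\sum_v\xi^v+\sum_{\{v,w\}}\lambda^{m+j}Q_{vw}\in V_D(u).
\]
Given $X_W$, the mean of $\xi^v$ is $x\phi(X_v)$ and the mean of $Q_{vw}$ is
$s(\sm^*\phi)(X_v,X_w)$. Hence
\begin{equation}\label{eq:first}
 \E[\phi(X_u)f]=\sigma^mx+\beta\tau ms+O(x^2).
\end{equation}

We now estimate the terms of $\E f^2$. First, $\E(\xi^v)^2\le x$ and
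$\E\xi^v\xi^w=\lambda^{2j}x^2$. Second, the law of $(X_v,X_w)$ has density
$1+O(\lambda^{2j})$ with respect to $\pi\otimes\pi$. Tensorizing the inequality in
\eqref{eq:xi} therefore gives $\E Q_{vw}^2\le(1+O(\lambda^{2j}))\beta s$.

For the remaining terms, write $\sm^*\phi=\sum_l\phi_l\otimes h_l$, with $(h_l)$ an
orthonormal basis of $U$. Averaging $Q_{vw}$ over $T_w$ given $X_w$ leaves
$\sum_lY_lh_l(X_w)$, where $Y_l=\sum_ig(D-i)\xi_i^v(\phi_l)$. By \eqref{eq:xi},
$\E Y_l^2=O(x^3)$. The mean of $h_l(X_w)$ given the values on $T_v$ is
$\lambda^{2j}h_l(X_v)$, so $\E\xi^vQ_{vw}=O(\lambda^{2j}x^2)$. The same averaging
shows that $\E Q_{vw}Q_{vw'}=O(x^3)$ for $w\ne w'$. In all other terms the two
factors involve disjoint subtrees, at least three in total, and conditioning on
$X_W$ gives $O(x^3)$. Summing with \eqref{eq:pairs},
\begin{equation}\label{eq:secondmoment}
 \E f^2\le\sigma^mx+2\tau mx^2+\beta\tau ms+O(x^2)+O_m(x^3).
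\end{equation}
Finally, $\Phi_D(n+m)\ge2\E[\phi(X_u)f]-\E f^2$. So (2) follows from
\eqref{eq:first} and \eqref{eq:secondmoment}.
\end{proof}

We will use power profiles $g(k)=x(k/D)^a$ with $a>0$. For these and $|S|=j$, the
quantity $s_S$ is the mass, under the product of the measures $d\big(x(t/D)^a\big)$,
of a union of unit cubes. Up to a null set, this union lies between the simplices
$\{\sum t_v\le D-j\}$ and $\{\sum t_v\le D\}$. Dirichlet's integral gives
\begin{equation}\label{eq:dirichlet}
 \Big(1-\frac jD\Big)_+^{ja}\,\frac{\Gamma(a+1)^j}{\Gamma(ja+1)}\,x^j
 \le s_S\le\frac{\Gamma(a+1)^j}{\Gamma(ja+1)}\,x^j .
\end{equation}
In particular $s\sim x^2/\binom{2a}a$ for large $D$. The function $\binom{2a}a$
increases strictly from $1$ to $\infty$ on $[0,\infty)$. So the quadratic term of
$\Theta$ changes sign at $a=\alpha$ when $\beta>2$.

\subsection{Proof of Theorem~\ref{thm:critical}}
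We decrease $\varepsilon$ finitely many times along the proof.

{\bf The lower bound.} Let $a=\alpha-\eta$. By Lemma~\ref{lem:cap}(2) we have
$\Phi_D(n)\ge c_n$, so we may assume that $a>0$. Then $\beta/\binom{2a}a>2$. By
\eqref{eq:dirichlet} and Proposition~\ref{prop:second}(2), we can choose $D_0$,
then $m$, and then $\delta>0$ such that, for $D>D_0$ and $x\le\delta$,
\begin{equation}\label{eq:up}
 \Phi_k(n)\ge x(k/D)^a\ \text{ for all }k\le D
 \quad\Longrightarrow\quad\Phi_D(n+m)\ge\sigma^mx+x^2 .
\end{equation}
Decrease $\delta$ so that $\delta\le c_n$ for $n<m$, and then $\varepsilon$ so that
$\sigma^m\ge1-\delta$. We claim that
\[
 \Phi_D(n)\ge x_{D,n}:=\min\{\delta,(D/D_0)^ac_n\}.
\]
This holds if $D\le D_0$ or $n<m$. Assume it at height $n$ for all degrees, and
let $D>D_0$. Since $x_{k,n}\ge(k/D)^ax_{D,n}$ for $k\le D$, we may apply
\eqref{eq:up} with $x=x_{D,n}$. If $x=\delta$, we get $\Phi_D(n+m)\ge\delta$.
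Otherwise we get $\Phi_D(n+m)\ge(D/D_0)^a\sigma^mc_n$. This suffices, because
$1/c_{n+1}=1/(\sigma c_n)+1-1/d$ implies $c_{n+m}\le\sigma^mc_n$.

{\bf The upper bound.} Let $a=\alpha+\eta$, so that $\beta/\binom{2a}a<2$. By
\eqref{eq:dirichlet} and Proposition~\ref{prop:second}(1), we can fix $m>r$ and
$x_0\le1$ such that, for $x\le x_0$,
\begin{equation}\label{eq:down}
 \gamma_k(n)\le x(k/D)^a\ \text{ for all }k\le D
 \quad\Longrightarrow\quad
 \gamma_D(n+m)\le\sigma^mx-2x^2\le\frac{\sigma^mx}{1+x}.
\end{equation}
Here and below, $\frac34\le\sigma^m\le2$. Take $\kappa$ from
Proposition~\ref{prop:step} for this $m$.

Since \eqref{eq:down} applies only to small $x$, we compare with a profile that
becomes steep before $x$ reaches $x_0$. We choose, in this order, a large $p$ and
small $\delta$, $t_0$ and $\varepsilon$. Define
\[
 \Psi(y)=y\max\{1,y/\delta\}^p,\qquad
 t_{i+1}=\frac{\sigma^mt_i}{1+\kappa t_i/2},\qquad
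 \psi_i(D)=\Psi(D^at_i).
\]
We require $\Psi(2^a\delta)\le x_0/2$. For small $t_0$ and $\varepsilon$, the
sequence $(t_i)$ is nonincreasing and
\begin{equation}\label{eq:slow}
 \frac{\psi_{i+1}(D)}{\psi_i(D)}\ge\Big(\frac{t_{i+1}}{t_i}\Big)^{p+1}
 \ge\max\Big\{\frac12,\frac{\sigma^m}{1+\kappa\delta/2}\Big\}.
\end{equation}
We claim that for some $n_0$ and every $n'\in[n_0,n_0+m)$,
\begin{equation}\label{eq:barrier}
 \hg_D(n'+im)\le\psi_i(D)\qquad\text{for all }i\ge0,\ D\ge1 .
\end{equation}
For $i=0,1$ we have $\psi_i(D)\ge D^at_0/2$, so only boundedly many $D$ need
checking. They are covered by \eqref{eq:claim} if we take $n_0$ large and then
decrease $\varepsilon$, since $c_n=O(1/n)$ at $\sigma=1$.

Assume \eqref{eq:barrier} for $i-1$ and $i$. Put $n=n'+im$ and $\psi=\psi_i(D)$.
We may assume that $\psi_{i+1}(D)<1/\kappa$. We first show that
\begin{equation}\label{eq:onestep}
 \hg_D(n+m)\le\frac{\sigma^m\psi}{1+\kappa\psi/2}.
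\end{equation}

\underline{Case 1: $D^at_i\le2^a\delta$.} Since $\Psi(y)/y$ is nondecreasing, we
have $\psi_i(k)\le(k/D)^a\psi$ for $k\le D$. So \eqref{eq:down} applies with
$x=\psi/(1-\kappa\psi)\le x_0$. It gives
$\gamma_D(n+m)\le\sigma^m\psi/(1+(1-\kappa)\psi)$, which implies
\eqref{eq:onestep}.

\underline{Case 2: $D^at_i>2^a\delta$.} For $l\in\{i-1,i\}$ we have
$\psi_l(D')\le2^{-ap}\psi_l(D)$, and $\psi_l(D)\le4/\kappa$ by \eqref{eq:slow}.
Choose $p$ large in terms of $a$, $\pi$, $d$ and $m$. Then
Proposition~\ref{prop:step} applies with $B=4d^{2m}/\kappa$, and gives
$\gamma_D(n+m)\le\sigma^m\psi(1+\kappa\psi/4)$. Thus
\[
 \frac1{\hg_D(n+m)}\ge\kappa+\sigma^{-m}\Big(\frac1\psi-\frac\kappa4\Big)
 \ge\sigma^{-m}\Big(\frac1\psi+\frac\kappa2\Big),
\]
which is \eqref{eq:onestep}.

The right side of \eqref{eq:onestep} is at most $\psi_{i+1}(D)$. For
$\psi>\delta$ this follows from \eqref{eq:slow}. For $\psi\le\delta$ it follows
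from $\psi=D^at_i\ge t_i$ and the definition of $t_{i+1}$. This proves
\eqref{eq:barrier}.

By \eqref{eq:Phigamma}, $\Phi_D(n'+im)\le CD^at_i$ when $D^at_i\le\delta$, and the
same bound is trivial otherwise. The recursion
$1/t_{i+1}=\sigma^{-m}(1/t_i+\kappa/2)$ shows that $t_i\le Cc_{n'+im}$. Depths
below $n_0$ are absorbed in the constant. \qed

\section{Optimal Exponent: Many States}\label{sec:largeq}

We prove Theorem~\ref{thm:largeq}, keeping the norm and the notation
$\sigma=d\lambda^2$ of Section~\ref{sec:critical}.

{\bf The upper bound.} Let $a=(\frac12+\eta)\log_2q$, and now define $\hg$ with
$\kappa=1-\lambda$. We show by induction on $n$ that
$\hg_D(n)\le D^a\sigma^n/\kappa$ for all $D$. This is trivial for $n=0$. For the
step, put $x=D^a\sigma^n/\kappa$. We may assume that $\sigma x<1/\kappa$.

Regard $T_{d,n+1}$ as $d$ trees glued at their roots, each consisting of an edge
followed by $T_{d,n}$. We have $\var_{M(z,\cdot)}(h)\ge\kappa\|h\|^2$. By the law of
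total variance, the value of $\gamma_k$ at the root of each of these trees is at
most $\lambda^2\hg_k(n)\le\lambda^2x(k/D)^a$. Apply Lemma~\ref{lem:tensor} to this
family, with $\by=(z,\dots,z)$. The signal of $f$ is the function
$y\mapsto F(y,\dots,y)$.

For $Q\in U^{\otimes j}$, consider the function
$y\mapsto(\delta_y-\delta_z)^{\otimes j}Q$. Its norm in $U$ is $\|Q\|$ if $j=1$.
In general its norm is at most $2^jq^{(j-1)/2}\|Q\|$. To see this, expand it into
$2^j$ terms. Apart from the constant $Q(z,\dots,z)$, each term evaluates $Q$ at
$q$ distinct points of $[q]^j$ as $y$ varies, so its second moment is at most
$q^{j-1}\|Q\|^2$. By \eqref{eq:taylor}, \eqref{eq:dirichlet} and the
Cauchy--Schwarz inequality,
\[
 \gamma_D(n+1)\le\sigma x+\sum_{j=2}^d\binom dj4^jq^{j-1}
 \frac{\Gamma(a+1)^j}{\Gamma(ja+1)}\,x^j .
\]
By Stirling's formula and $j^j\ge4^{j-1}$, the ratio of Gamma functions is
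$O_d((a4^{-a})^{j-1})$. Now $qa4^{-a}\to0$ as $q\to\infty$, and
$x<1/(\kappa\sigma)$. So for large $q$ the right side is at most
$\sigma x(1+\kappa\sigma x)$. Hence $\hg_D(n+1)\le\sigma x$, and
\eqref{eq:Phigamma} gives the upper bound.

{\bf The lower bound.} As in \cite{Mos}, we follow a single color. Let $p=1/q$ and
$Y_v=\mathbf 1\{X_v=1\}$. This is a two-state broadcast process with
$\E[Y_v\mid Y_u]=p+\lambda^j(Y_u-p)$ for $v\in L_j(u)$. For $K\ge1$, call a function
$f$ of the variables $Y$ at the leaves of $T_u$ \emph{good} if
\[
 \E[f\mid Y_u=y]=y,\qquad\var(f\mid Y_u=y)\le K(y+p)\qquad(y=0,1).
\]
At a leaf, $Y_u$ itself is good.

Suppose that $f_v$ is good for each $v\in L_t(u)$, where $t\ge1$. For a child
$u_i$ of $u$, put
\[
 g_i=p+\lambda^{-t}d^{1-t}\sum_{v\in L_{t-1}(u_i)}(f_v-p).
\]
Then $\E[g_i\mid Y_u=y]=y$. Summing the variances of the martingale differences,
and using $d\lambda>1>\sigma$, we obtain
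\begin{align}
 \var(g_i\mid Y_u=y)
 &\le d\sum_{j=1}^t\sigma^{-j}(p+\lambda^jy)+d\sigma^{-t}K(2p+\lambda^ty)\notag\\
 &\le B\big(y+K(d\lambda)^{-t}y+K\sigma^{-t}p\big),\label{eq:onecolor}
\end{align}
where $B$ depends only on $d$ and $\lambda$.

Set $K=(2+2B)^2$, and let $t$ be the largest integer with
$BK\sigma^{-t}\le\sqrt q$. For large $q$ we have $K(d\lambda)^{-t}\le1$ and
$\sigma^{-t}\ge q^{1/2-\eta}$. By \eqref{eq:onecolor},
\[
 \E[g_i^2\mid Y_u=0]\le\sqrt p,\qquad\E[g_i^2\mid Y_u=1]\le\sqrt K .
\]
Since $g_1$ and $g_2$ are independent given $Y_u$, the product $g_1g_2$ is good.
So for every $j$ there is a good function of degree $2^j$ at height $jt$.

Take $j=\min\{\lfloor\log_2D\rfloor,\lfloor\ell/t\rfloor\}$, and apply
\eqref{eq:onecolor} to the remaining $\ell-jt$ levels, if there are any. This
gives $\Phi_D(\ell)\ge c\,\sigma^{\ell-jt}$, where $c=c(d,\lambda,q)>0$. Finally,
\[
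 \sigma^{\ell-jt}\ge\sigma^t\min\{1,D^{(\frac12-\eta)\log_2q}\sigma^\ell\}.
\]
This completes the proof. \qed

\appendix

\section{Jordan Blocks at the Threshold}\label{sec:jordan}

We prove Proposition~\ref{prop:jordan}. Let $d\lambda^2\le1$, and use the norm
associated with any admissible $\theta$.

{\bf Degree 1.} We show that $\gamma_1(\ell)=O(1/\ell)$ for large $\ell$. For a
degree $1$ function $G$ of the leaves, put $s_j=d^{-j/2}\sum_{|w|=j}h_w$. By
Lemma~\ref{lem:observe}, the Cauchy--Schwarz inequality on each level, and
\eqref{eq:varlower},
\[
 \sum_{j=r}^{\ell-r}\|s_j\|^2\le C\sum_{j=r+1}^{\ell}b(s_j)^2\le C'\var^zG .
\]
Also $s_{j-1}=\sqrt d\,Ms_j$. The eigenvalues $\omega_1,\dots,\omega_{q-1}$ of
$\sqrt d\,M$ on $U$, listed with multiplicity, lie in the closed unit disc. Let
$n=\lfloor\ell/(2q)\rfloor\ge r$ and $k=2n(q-1)\le\ell-r$, and write
\[
 \prod_{i=1}^{q-1}\Big(t^{2n}-\frac1n\sum_{j=n+1}^{2n}\omega_i^jt^{2n-j}\Big)
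 =t^k-\sum_{j=n+1}^ka_jt^{k-j}.
\]
The $i$th factor vanishes at $\omega_i$, so the Cayley--Hamilton theorem gives
$s_0=\sum_ja_js_j$. By Young's convolution inequality,
$\sum_j|a_j|^2\le4^q/n$. Hence $\|s_0\|^2\le C\var^zG/\ell$.

{\bf Bounded degree.} Suppose that $\gamma_{D'}(n)\to0$ as $n\to\infty$. By
Lemma~\ref{lem:apriori}, $\gamma_D(n)$ is bounded for large $n$. Fix a large
$m'$, and apply Lemma~\ref{lem:linear} with $W=L_{m'}(u)$. As the height of $u$
tends to infinity, we get
\[
 \|\E_uf\|\le\gamma_1(m')^{1/2}(e_0+\omega)+C\omega
 \le\big(\gamma_1(m')^{1/2}+o(1)\big)(\var^zf)^{1/2}.
\]
Thus $\limsup_n\gamma_D(n)\le\gamma_1(m')$. Let $m'\to\infty$ and use induction on
$D$. The first assertion follows from \eqref{eq:Phigamma}.

{\bf The example.} Let $q=3$, $\lambda=d^{-1/2}$, $\phi_1=(1,0,-1)$ and
$\phi_2=\phi_1^2-\frac23$. Define $M$ by
\[
 M\mathbf 1=\mathbf 1,\qquad M\phi_1=\lambda\phi_1,\qquad
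 M\phi_2=\lambda(\phi_2+\phi_1).
\]
For large $d$ this is a positive transition matrix, and $\pi$ is uniform. We have
$M^j\phi_2=\lambda^j(\phi_2+j\phi_1)$.

Let $J=\lfloor\ell^{2/3}\rfloor$. For $|w|=J$ and $i=1,2$, let $S_{w,i}$ be
$\lambda^{J-\ell}$ times the average of $\phi_1(X_v)$ over the leaves below the
$i$th child of $w$. Given $X_w$, it has mean $\phi_1(X_w)$ and second moment
$O(\ell)$, by the computation in Lemma~\ref{lem:cap}(2). The degree $2$ function
$f=\sum_{|w|=J}S_{w,1}S_{w,2}$ therefore satisfies
\[
 \var f\le Cd^J\ell^2+\var\sum_{|w|=J}\phi_2(X_w)\le Cd^J(\ell^2+J^3).
\]
On the other hand, $\E_\rho f=d^{J/2}(\phi_2+J\phi_1)$ up to an additive constant.
Hence $\Phi_2(\ell)\ge cJ^2/(\ell^2+J^3)\ge c'\ell^{-2/3}$, whereas
$\Phi_1(\ell)=O(1/\ell)$. \qed

\end{document}
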